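\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\bZ{{\mathbb Z}}
\def\sU{{\cal U}}
\def\sF{{\cal F}}
\def\sG{{\cal G}}
\def\sE{{\cal E}}
\def\eps{\varepsilon}
\def\lam{\lambda}
\def\CP{{\rm CP}}
\def\Ca{{\rm Cap}}

\begin{document}

\title{The number of most visited sites of a Markov chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $X_n$ be a Markov chain on a countable set, and let $A_n$ be
the number of sites that have been its unique most visited site at some time
up to $n$. We prove that
\[\E A_n\le c(\log n)^9,\]
where $c$ is an absolute constant. Nothing is assumed about the chain. For
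random walks on graphs of bounded degree, a bound of the same order holds when
ties are counted. The case of $\bZ$ is a conjecture of Erd\H{o}s and
R\'ev\'esz. We also prove that the most visited site of simple random walk is
transient on every infinite connected regular graph.

\vskip.2cm
\noindent\emph{Subject Classification: Primary 60J10; Secondary 60J55, 60G50}
\end{abstract}

\section{Introduction}\label{S:intro}

Let $X_n$ be a Markov chain on a countable set $S$, let
$N^x_n=\sum_{j=0}^n1_{(X_j=x)}$, and let $N^*_n=\max_xN^x_n$. The elements of
$\sU_n=\{x:N^x_n=N^*_n\}$ are the most visited, or favorite, sites at time
$n$. For simple random walk on $\bZ$ their study began with Bass and Griffin
\cite{BG} and Erd\H{o}s and R\'ev\'esz \cite{ER}. Although the walk is
recurrent, its most visited site is not. It was shown in \cite{BG} that
\begin{equation}\label{escape}
\lim_{n\to\infty}\frac{\min\{|x|:x\in\sU_n\}}{\sqrt n/(\log n)^\gamma}=\infty,
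\qquad\mbox{a.s.},
\end{equation}
when $\gamma>11$. Bass \cite{Bass} obtained \eqref{escape} for all $\gamma>1$,
and by Lifshits and Shi \cite{LS} it fails for $\gamma=1$.

These results say where the most visited site is. Erd\H{o}s and R\'ev\'esz
also asked how many different sites ever play this role. Let
\[A_n=\#\{x:\sU_j=\{x\}\mbox{ for some }j\le n\},\qquad
\bar A_n=\#\bigcup_{j\le n}\sU_j.\]
They conjectured that on $\bZ$ the number $\bar A_n$ is bounded by a power of
$\log n$; see \cite{ER} and the lists of problems in \cite{Revesz} and
\cite{ST}.

One always has $A_n\le N^*_n$. On $\bZ^d$ with $d\ge2$ this is already a
logarithmic bound, since $N^*_n=O((\log n)^2)$ by Erd\H{o}s and Taylor
\cite{ET}; ties in these dimensions are treated in \cite{HLOZ}. On $\bZ$,
however, $N^*_n$ is about $\sqrt n$, as large as the range. T\'oth \cite{Toth}
and Ding and Shen \cite{DS} determined how many sites can be most visited at
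the same time. We know of no published logarithmic bound on their total number.

Transience of the most visited site has been extended to symmetric stable
processes \cite{BES} and to certain other L\'evy processes \cite{Marcus}, and
\cite{EK} has a related result for symmetric Markov processes. These papers
depend on symmetry through isomorphism theorems. For biased walks on trees the
most visited site can behave quite differently \cite{HS}.

We show here that the phenomenon conjectured by Erd\H{o}s and R\'ev\'esz is a
consequence of the Markov property alone. Every Markov chain, whether or not it
is reversible, recurrent or spatially homogeneous, satisfies
$\E A_n\le c(\log n)^9$, with one and the same constant $c$. The conjecture
follows, on $\bZ$ and on all graphs of bounded degree. We also extend the
theorem of Bass and Griffin to all regular graphs. See Theorems \ref{T:main},
\ref{T:ties} and \ref{T:escape}.

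The idea is as follows. For each $k$, at most one site is the first to be
visited $k$ times, so the probabilities of these events sum to at most 1. We
divide the values of $k$ into short windows. We then show that a site is not
much more likely to be first somewhere in a window than at a typical point of
the window. This requires an anticoncentration estimate for nonnegative
compound Poisson vectors, Proposition \ref{P:shift}. It is related to Nazarov's
inequality for Gaussian measures \cite{Nazarov}, but its error is multiplicative
rather than additive. The use of short windows is taken from \cite{Bass}, and
the combination of a change of measure with H\"older's inequality from
\cite{Bass} and \cite{Novikov}. The decomposition of a path into its loop
erasure and a Poisson cloud of loops, which is well known, takes the place of
the Ray-Knight theorems.

Section \ref{S:prelim} contains the statements of the theorems and the loop
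decomposition. Section \ref{S:est} gives three estimates on sums of nonnegative
random vectors. We apply them to one site and one window in Section
\ref{S:window}, and sum over sites and windows in Section \ref{S:fixed}. Ties
and regular graphs are dealt with in Section \ref{S:rw}.

\section{Preliminaries}\label{S:prelim}

Our main result is the following.

\begin{theorem}\label{T:main}
There is an absolute constant $c$ such that, for every Markov chain on a
countable set, every initial distribution, and every $n\ge2$,
\[\E A_n\le c(\log n)^9.\]
If $\gamma>9$, then $A_n/(\log n)^\gamma\to0$, a.s.
\end{theorem}

Ties cannot be counted without some hypothesis, since $\bar A_n=n+1$ when
$X_n=n$. A weak one suffices.

\begin{theorem}\label{T:ties}
Let $\delta>0$, and suppose $S$ carries a graph with degrees at most $d$.
Suppose that from each $x$ the chain has probability at least $\delta$ of
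returning to $x$ while visiting only neighbors of $x$ in between. Then for
$n\ge2$
\[\E\bar A_n\le c\,(d+1)\delta^{-1}(\log n)^9,\]
with $c$ absolute. If $\gamma>9$, then $\bar A_n/(\log n)^\gamma\to0$, a.s.
\end{theorem}

This covers lazy chains (take the graph with no edges) and uniformly elliptic
walks on graphs of bounded degree. It also covers every random walk on a
countable group that can return to the identity $e$: choose a possible path
$e,h_1,\ldots,h_m,e$ with $h_i\ne e$, and join each $x$ to the sites
$xh_i^{\pm1}$.

\begin{theorem}\label{T:escape}
Let $X_n$ be simple random walk on an infinite connected $d$-regular graph,
started at $o$. Let $V_n$ be the distance from $o$ to $\sU_n$, and let $B(R)$
be the ball of radius $R$ about $o$. Then $V_n\to\infty$, a.s. There is an
absolute constant $\gamma$ such that, if the walk is recurrent,
\[\lim_{n\to\infty}\frac{V_n\log\#B(V_n)}{N^o_n/(\log N^o_n)^\gamma}=\infty,
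\qquad\mbox{a.s.}\]
\end{theorem}

Until Section \ref{S:rw} we fix $n\ge2$ and kill the chain with probability
$1/n$ at each step, independently. If it is alive at times $0,\ldots,\zeta-1$,
then
\[\E\zeta=n,\qquad\E\zeta^2\le2n^2,\qquad\P(\zeta>n)\ge\tfrac14.\]
The \emph{weight} of a finite path is the product of the transition
probabilities of the killed chain along it.

Fix a site $x$. Vectors are indexed by $S\setminus\{x\}$, and inequalities
between them are meant coordinatewise. Let $q$ be the probability that the
killed chain started at $x$ returns to $x$, and suppose $q>0$. An
\emph{excursion} is the path up to this return, conditioned on the return taking
place. Let $\xi(y)$ be its number of visits to $y$. Let $f_y$ be the
probability that the killed chain started at $y$ returns to $y$ before hitting
$x$, and set
\[g_y=\frac1{1-f_y},\qquad\rho_y=\P(\xi(y)>0).\]
Cutting the excursion at its visits to $y$ shows that
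\begin{equation}\label{geom}
\P(\xi(y)=j)=\rho_y(1-f_y)f_y^{j-1},\qquad j\ge1.
\end{equation}
Also $\sum_y\rho_y\le\E\zeta/q=n/q$. Moments will be bounded by means of
\begin{equation}\label{series}
\sum_{j\ge1}j^it^{j-1}\le i!\,(1-t)^{-i-1},\qquad0\le t<1,
\end{equation}
which follows from $j^i\le j(j+1)\cdots(j+i-1)$.

A \emph{loop} is a path $(\omega_0,\ldots,\omega_j)$ with
$\omega_0=\omega_j$ that avoids $x$. Its occupation vector is
$v(y)=\#\{1\le i\le j:\omega_i=y\}$. Give each loop with $j\ge1$ steps a mass
equal to its weight divided by $j$, and let $\mu$ be the resulting measure on
occupation vectors. For a finite set $\Gamma$, let $\mu_\Gamma$ be the
restriction of $\mu$ to the vectors that do not vanish identically on $\Gamma$.
Let $\beta_\Gamma(y)=\int v(y)\,d\mu_\Gamma$. We write $\CP(\lam)$ for the law
of the sum of the points of a Poisson process with finite intensity $\lam$.

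Part (1) below is known; see \cite[Chapter 9]{LL} and \cite{LeJan}. We include
its short proof.

\begin{proposition}\label{P:loops}
Remove the two endpoints of an excursion, erase loops chronologically, and let
$\Gamma$ be the set of sites that remain.

\noindent(1) Given $\Gamma$, the vector $\xi-1_\Gamma$ has law
$\CP(\mu_\Gamma)$.

\noindent(2) We have $\mu(v(y)>0)=\log g_y$ and $\beta_\Gamma(y)\le g_y-1$.
For $i\ge2$,
\[\int v(y)^2\,d\mu_\Gamma\ge g_y\beta_\Gamma(y),\qquad
\int v(y)^i\,d\mu_\Gamma\le i!\,g_y^{i-1}\beta_\Gamma(y).\]
\end{proposition}

\begin{proof}
Let $x\in U$ and $y\notin U$. Consider the loops from $y$ that avoid $U$ and
end at their first return to $y$. Let $Q$ be the image of their weights under
the occupation vector, and let $f<1$ be the mass of $Q$. Weights and occupation
vectors are unchanged by cyclic shifts. Restarting each loop at a uniformly
chosen visit to $y$ therefore gives
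\begin{equation}\label{reroot}
\mu|_{\{v(y)>0,\ v=0\ {\rm on}\ U\}}=\sum_{j\ge1}Q^{*j}/j.
\end{equation}
By comparing Laplace transforms, the compound Poisson law with this intensity
is $(1-f)\sum_{j\ge0}Q^{*j}$. This is the law of the occupation vector of a
loop from $y$ avoiding $U$, possibly of length 0, chosen with probability
proportional to its weight.

The excursions with loop erasure $y_1,\ldots,y_m$ are obtained, each exactly
once, by inserting into $x,y_1,\ldots,y_m,x$ a loop at each $y_i$ that avoids
$U_i=\{x,y_1,\ldots,y_{i-1}\}$. Weights multiply, so these loops are
conditionally independent. The sets $\{v(y_i)>0,\ v=0\mbox{ on }U_i\}$
partition the support of $\mu_\Gamma$, and (1) follows.

By \eqref{reroot}, $\mu(v(y)=j)=f_y^j/j$ and
$\mu_\Gamma(v(y)=j)=(f_y^j-h^j)/j$. Here $h=0$ if $y\in\Gamma$; otherwise $h$ is
the probability of returning to $y$ before hitting $\Gamma\cup\{x\}$. With
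$g'=1/(1-h)\ge1$, summation gives $\beta_\Gamma(y)=g_y-g'$ and
$\int v(y)^2d\mu_\Gamma=(g_y+g'-1)\beta_\Gamma(y)$. Finally, by \eqref{series},
\[\int v(y)^i\,d\mu_\Gamma=\int_h^{f_y}\sum_jj^it^{j-1}\,dt
\le i!\,g_y^{i-1}\int_h^{f_y}\frac{dt}{(1-t)^2}
=i!\,g_y^{i-1}\beta_\Gamma(y).\qedhere\]
\end{proof}

We recall two standard inequalities; see \cite[Chapter 2]{BLM}. Let $Z$ be a
sum of independent nonnegative variables whose $i$th moments add up to at most
$i!\,\sigma^2\kappa^{i-2}$ for every $i\ge2$. Bernstein's inequality says that
\begin{equation}\label{bern}
\P\big(|Z-\E Z|\ge2\sigma\sqrt\theta+\kappa\theta\big)\le2e^{-\theta}.
\end{equation}
If instead the summands lie in $[0,1]$, Chernoff's bounds say that
$\P(Z\le m/2)\le e^{-m/8}$ when $\E Z\ge m$, and $\P(Z\ge2m)\le e^{-m/3}$ when
$\E Z\le m$. The same statements hold for compound Poisson variables, with
integrals against the intensity in place of sums of moments.

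Constants denoted $c,c_0,c_1,\ldots$ are positive and absolute, and need not be
the same at each occurrence. Throughout, $\ell$ is an integer with
$\log n\le\ell\le n$ that exceeds a sufficiently large absolute constant. A
quantity is \emph{negligible} if it is at most $c_1n^{c_1}e^{-c_2\ell}$, and
$\eps$ stands for any such quantity. Eventually $\ell$ will be a large multiple
of $\log n$.

\begin{remark}
We do not claim that the exponent 9 is the best possible. Some power of
$\log n$ is needed. For the chain on $\bZ$ that stays put or steps to the right
with equal probabilities, $A_n$ counts records among independent geometric
variables and is of order $\log n$. On $\bZ$, Theorem \ref{T:escape} gives
\eqref{escape} for some $\gamma$, but not the sharp range found in \cite{Bass}.
\end{remark}

\section{Some estimates}\label{S:est}

The first estimate is a lower tail bound of a familiar kind; compare
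\cite{Maurer} and \cite{Wu}.

\begin{proposition}\label{P:tail}
Let $\eta_1,\ldots,\eta_j$ be i.i.d.\ random vectors and let $\phi$ be a bounded
function of them. Let $\phi_i$ be its value when $\eta_i$ is replaced by 0. If
$0\le\phi-\phi_i\le H(\eta_i)$ for all $i$, then for $t>0$
\[\P(\phi\le\E\phi-t)\le\exp\Big(-\frac{t^2}{2j\,\E H(\eta_1)^2}\Big).\]
\end{proposition}

\begin{proof}
Let $\sF_i=\sigma(\eta_1,\ldots,\eta_i)$ and
$\Delta_i=\E[\phi-\phi_i\mid\sF_i]$, so that $0\le\Delta_i\le H(\eta_i)$. Since
$\phi_i$ does not involve $\eta_i$, the increments of the martingale
$\E[\phi\mid\sF_i]$ are $\Delta_i'=\Delta_i-\E[\Delta_i\mid\sF_{i-1}]$. From
$e^{-a}\le1-a+a^2/2$ for $a\ge0$ we get, for $\theta>0$,
\[\E[e^{-\theta\Delta_i'}\mid\sF_{i-1}]\le
\exp\big(\theta^2\E H(\eta_1)^2/2\big).\]
Multiply these bounds, apply Markov's inequality, and optimize in $\theta$.
\end{proof}

The next proposition is the main estimate. Many constraints may be relaxed at
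once, and the probability changes by only a constant factor.

\begin{proposition}\label{P:shift}
Let $\lam$ be a finite measure on nonnegative vectors and let $\Sigma$ have law
$\CP(\lam)$. Let $I$ be a set of at most $2n^2$ coordinates. Suppose that for
$y\in I$ we have $\sigma_y^2=\int v(y)^2d\lam\in(0,\infty)$ and
\begin{equation}\label{mom}
\int v(y)^i\,d\lam\le i!\,\sigma_y^2\,(2\ell^{-7/2}\sigma_y)^{i-2},\qquad i\ge3.
\end{equation}
Let $b$ be a vector with entries in $(-\infty,\infty]$. Let
$b'(y)=b(y)+2\ell^{-2}\sigma_y$ for $y\in I$, and $b'(y)=b(y)$ otherwise. Then
\[\P(\Sigma\le b')\le c\,\P(\Sigma\le b)+\eps.\]
\end{proposition}

\begin{proof}
By rescaling the coordinates we may take $\sigma_y=1$ on $I$. Give the Poisson
points independent uniform marks in $[0,1]$. Let $\sF_t$ be generated by the
marked points with marks at most $t$, and let $\Sigma_t$ be their sum. On $I$
put
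\[m=\int v\,d\lam,\qquad M_t=\Sigma_t+(1-t)m.\]
Let $B=\{\Sigma\le b'\}$, $\delta=\ell^{-1/2}$, $t_0=1-\ell^{-1}$ and
$t_1=1-\ell^{-2}$.

For a measure $\nu$ on $I$ let
$\sE(\nu)=\int(\sum_y\nu_yv(y))^2d\lam$. Because the vectors are nonnegative,
$\sE$ is increasing in $\nu$. For $F\subset I$ let $1/\Ca(F)$ be the minimum of
$\sE$ over probability measures on $F$, and fix a minimizer $\nu^F$. Set
$\Ca(\emptyset)=0$.

\medskip\noindent\emph{Step 1.} We show that for a nonrandom set $F\subset I$,
\begin{equation}\label{cap1}
\P(M_1-M_{t_0}\le6\delta\mbox{ on }F)\le e^{-c\,\Ca(F)}.
\end{equation}
Let $W_y=(M_1-M_{t_0})(y)/\delta$. By \eqref{mom} its characteristic function
is $\exp(-\theta^2/2+O(|\theta|^3\ell^{-3}))$. Hence $\P(W_y\ge7)\ge c_0$ for
large $\ell$, and
\[\phi=\sum_y\nu^F_y\min\{1,(W_y-6)^+\}\]
has mean at least $c_0$. It vanishes on the event in \eqref{cap1}.

Cut $(t_0,1]$ into $j$ equal intervals and let $\eta_i$ be the increment of
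$\Sigma_t$ over the $i$th one. Proposition \ref{P:tail} applies with
$H(v)=\delta^{-1}\sum_y\nu^F_yv(y)$, and $j\,\E H(\eta_1)^2\to\sE(\nu^F)$ as
$j\to\infty$. This proves \eqref{cap1}.

\medskip\noindent\emph{Step 2.} Now define the random sets
\[F_0=\{y\in I:M_{t_0}(y)>b(y)-5\delta\},\qquad
F_1=\{y\in I:M_{t_1}(y)>b(y)-\delta\}.\]
We show that
\begin{equation}\label{cap2}
\P(B,\ \Ca(F_1)>\ell)\le\eps.
\end{equation}
On $B$ we have $M_1-M_{t_0}\le6\delta$ on $F_0$. Conditioning on $\sF_{t_0}$
and using \eqref{cap1},
\begin{equation}\label{cap3}
\P(B,\ \Ca(F_0)>\ell/4)\le\eps.
\end{equation}

Let $T$ be the event that, for every $y\in I$, $|M_{t_1}(y)-m(y)|\le\sqrt\ell$
and the sum of $v(y)^2$ over all the points is at most 2. Then $\P(T^c)$ is
negligible. For the first condition use \eqref{bern} with $\theta=\ell/16$. For
the second, \eqref{mom} with $i=\ell$ gives
\[\lam(v(y)>\ell^{-2})\le\ell^7(2\ell^{-1/2})^\ell,\]
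and Chernoff's bound applies to $\ell^4v(y)^2$ summed over the points with
$v(y)\le\ell^{-2}$.

Let $\sG$ record all the points, and which of them have marks at most $t_1$.
Then $B$, $T$ and $F_1$ are $\sG$-measurable. Given $\sG$, the points with marks
at most $t_1$ have marks greater than $t_0$ independently, each with probability
$p=(t_1-t_0)/t_1\le\delta^2$. So $(M_{t_1}-M_{t_0})(y)$ has conditional mean
$p(M_{t_1}(y)-m(y))$. On $T$ this mean is at most $\delta$ and the conditional
variance is at most $2\delta^2$.

By Chebyshev's inequality, on $T$ each $y\in F_1$ belongs to $F_0$ with
conditional probability at least $3/4$. If $F_1\ne\emptyset$, it follows that
$\nu^{F_1}(F_0)\ge1/2$ with conditional probability at least $1/2$. When this
happens, the normalized restriction of $\nu^{F_1}$ to $F_0$ shows that
$\Ca(F_0)\ge\Ca(F_1)/4$. Thus
\[\P(B\cap T,\ \Ca(F_1)>\ell)\le2\,\P(B,\ \Ca(F_0)>\ell/4),\]
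and \eqref{cap2} follows from \eqref{cap3}.

\medskip\noindent\emph{Step 3.} We lower the coordinates in $F_1$ by deleting
points. If $0<\Ca(F_1)\le\ell$, let
\[H(v)=\Ca(F_1)\sum_y\nu^{F_1}_yv(y),\qquad\psi(v)=\min\{1,8H(v)\}.\]
Otherwise let $\psi=0$. The function $\psi$ is determined by $\sF_{t_1}$. Delete
each point $v$ with mark greater than $t_1$ independently with probability
$\psi(v)$. Let $\Delta$ be the sum of the deleted points. Given $\sF_{t_1}$, its
law is $\CP(\ell^{-2}\psi\lam)$.

Suppose $0<\Ca(F_1)\le\ell$ and $y\in F_1$. Norms are taken with respect to
$\lam$. Perturbing the minimizer toward the point mass at $y$ shows that
$\int Hv(y)\,d\lam\ge1$. Also $\|H\|_2^2=\Ca(F_1)\le\ell$. By \eqref{mom},
$\|v(y')\|_4^2\le10\ell^{-7/2}$ for all $y'\in I$, so that
$\|H\|_4^2\le10\ell^{-3/2}$. Since $8H-\psi\le64H^2$,
\begin{align*}
\int\psi\,v(y)\,d\lam&\ge8-64\|H\|_4^2\|v(y)\|_2\ge4,\\
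\int\psi\,v(y)^2\,d\lam&\le8\|H\|_2\|v(y)\|_4^2\le80\ell^{-3}.
\end{align*}
Using $e^{-a}\le1-a+a^2/2$ in the Laplace transform of $\Delta(y)$, we obtain
\[\P\big(\Delta(y)<2\ell^{-2}\mid\sF_{t_1}\big)\le
\exp\Big(-\frac{(2\ell^{-2})^2}{2\cdot80\ell^{-5}}\Big)=e^{-\ell/40}.\]

By \eqref{bern}, apart from an event of negligible probability,
$M_1-M_{t_1}\le\delta$ on $I$, and then $\Sigma\le b$ on $I\setminus F_1$. Off
$I$ we have $b'=b$. Together with \eqref{cap2}, these facts give
\begin{equation}\label{del}
\P(B)\le\P(\Sigma-\Delta\le b)+\eps.
\end{equation}

\medskip\noindent\emph{Step 4.} Given $\sF_{t_1}$, the surviving points with
marks greater than $t_1$ form a Poisson process with intensity
$\ell^{-2}(1-\psi)\lam$. Its density with respect to the process with intensity
$\ell^{-2}\lam$ is $\exp(\ell^{-2}\int\psi\,d\lam)\prod(1-\psi(v))$. The
$\ell$th moment of this density is
\[\exp\Big(\ell^{-2}\int\big[(1-\psi)^\ell-1+\ell\psi\big]d\lam\Big)
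\le\exp\Big(\frac12\int\psi^2d\lam\Big)\le e^{32\ell}.\]
H\"older's inequality yields
$\P(\Sigma-\Delta\le b)\le e^{32}\,\P(\Sigma\le b)^{1-1/\ell}$. For $a\in[0,1]$
we have $a^{1-1/\ell}\le ea+e^{1-\ell}$, as is seen by considering
$a\ge e^{-\ell}$ and $a<e^{-\ell}$ separately. The proposition now follows from
\eqref{del}.
\end{proof}

Coordinates that are rarely positive call for a different estimate.

\begin{proposition}\label{P:rare}
Let $\ell^8\le j\le2n$. Let $\eta_1,\ldots,\eta_{j+1}$ be i.i.d.\ nonnegative
vectors and let $Z_i=\eta_1+\cdots+\eta_i$. Let $J$ be a set of coordinates for
which $p_y=\P(\eta_1(y)>0)$ satisfies
\[\sup_{y\in J}jp_y\le4\ell^7,\qquad\sum_{y\in J}p_y\le2n^2.\]
Let $B$ be an event determined by $Z_j$ on which $Z_j\le b$ on $J$. Then
\[\P(B,\ Z_{j+1}(y)>b(y)\mbox{ for some }y\in J)\le\frac{c\,\ell^8}{j}\,\P(B)+\eps.\]
\end{proposition}

\begin{proof}
Call a vector \emph{bad} if it exceeds $b$ at some coordinate in $J$. Let
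$h=24\ell^7$, $i=\lfloor j/(2h)\rfloor$, and
$\pi(v)=\P(v+\eta_1\mbox{ is bad})$. On $B$, none of the $i$ vectors
$Z_{j-i}+\eta_t$, $j-i<t\le j$, is bad. Hence
$\P(B\mid Z_{j-i})\le(1-\pi(Z_{j-i}))^i$, and so
$\P(B,\ \pi(Z_{j-i})>\ell/i)\le e^{-\ell}$. It follows that
\begin{equation}\label{rare1}
\P(B,\ Z_{j-i}+\eta_{j+1}\mbox{ is bad})=\E[\pi(Z_{j-i});B]
\le\frac\ell i\,\P(B)+e^{-\ell}.
\end{equation}

Let $T$ be the event that, for each $y\in J$, at most $h$ of
$\eta_1,\ldots,\eta_j$ are positive at $y$. Then
\[\P(T^c)\le\sum_{y\in J}(ejp_y/h)^h\le2^{1-h}\sum_{y\in J}jp_y\le\eps.\]
Condition on $\eta_{j+1}$ and on the unordered collection
$\eta_1,\ldots,\eta_j$. This determines $B$, $T$ and $Z_{j+1}$, and leaves the
order uniformly distributed. If $B\cap T$ occurs and $Z_{j+1}$ is bad, choose
$y\in J$ with $Z_{j+1}(y)>b(y)$. With conditional probability at least
$1-hi/j\ge1/2$ we have $Z_{j-i}(y)=Z_j(y)$, and then $Z_{j-i}+\eta_{j+1}$ is bad
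as well. So $\P(B\cap T,\ Z_{j+1}\mbox{ is bad})$ is at most twice the left side
of \eqref{rare1}. Since $\ell/i\le c\ell^8/j$, the proof is complete.
\end{proof}

\section{Leading within a window}\label{S:window}

Let $s$ be an integer with $\ell^9\le s\le n$, and set
\[u=\lfloor s/\ell^8\rfloor,\qquad r=s+u.\]
Fix a site $x$ for which $q\ge1/2$, and a nonnegative vector $z$ such that
\begin{equation}\label{head}
z(y)\le s/5\quad\mbox{whenever }f_y\le1/2.
\end{equation}
Let $(\xi_i,\Gamma_i)$ be independent copies of $(\xi,\Gamma)$, and define
\[Y_k=z+\sum_{i=1}^k(\xi_i-1),\qquad D_k=\{Y_k\le0\}.\]
When $z$ counts the visits made before $x$ is first reached, $D_k$ says that $x$
is the first site to be visited $k+1$ times.

\begin{proposition}\label{P:window}
\[\P\Big(\bigcup_{k=s}^rD_k\Big)\le c\,\P(D_r)+\frac cu\sum_{k=s}^{r-1}\P(D_k)+\eps.\]
\end{proposition}

\begin{proof}
Let $a_y=\rho_yf_y=\P(\xi(y)\ge2)$. We divide the sites $y\ne x$ into four
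classes:
\begin{align*}
I_1&=\{y:a_y\ge\ell^7/s\},&I_2&=\{y\notin I_1:\rho_y<2\ell^7/s\},\\
I_3&=\{y\notin I_1:\rho_y\ge1/2\},&I_4&=\mbox{the remaining sites}.
\end{align*}
Since $\sum_y\rho_y\le2n$, at most $2n^2$ sites lie outside $I_2$. On
$I_3\cup I_4$ we have $f_y=a_y/\rho_y<1/2$. For $y\in I_1$ let
$\delta_y=\ell^{-2}g_y\sqrt{sa_y}$. For $s\le k\le r$ define
\[R_k=\{Y_k\le0\mbox{ on }I_2\cup I_3\},\qquad
B_k=R_k\cap\{Y_k(y)\le\delta_y\mbox{ for all }y\in I_1\}.\]

\medskip\noindent\emph{Step 1: increments.} Fix $y$ and drop it from the
notation. By \eqref{geom} and \eqref{series}, $(\xi-1)^+$ has mean $ag$ and
$i$th moment at most $i!\,ag^i$. So for $0<t\le1/(2g)$,
\begin{equation}\label{mgf}
\E e^{t(\xi-1)}\le1+tag+2t^2ag^2-(1-\rho)(1-e^{-t}).
\end{equation}

If $y\in I_4$, take $t=1/4$. The right side is at most
$1+a-\frac12(1-e^{-1/4})\le e^{-1/10}$. By \eqref{head},
$\P(Y_k(y)>0)\le e^{s/20-k/10}$. Hence
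\begin{equation}\label{four}
\P(Y_k(y)>0\mbox{ for some }y\in I_4)\le\eps,\qquad s\le k\le r.
\end{equation}

If $y\in I_1$, take $t=\ell/\delta_y$. Then $t\le\ell^{-1/2}/g$ and
$t^2ag^2=\ell^6/s$. Let $m=\E\xi-1=ag-(1-\rho)$. Substituting $1-\rho=ag-m$ and
$1-e^{-t}\ge t-t^2/2$ in \eqref{mgf} gives
\begin{equation}\label{mgf2}
\E e^{t(\xi-1)}\le\exp(tm^++3\ell^6/s).
\end{equation}

Suppose $tm>\ell/(2u)$ for some $y\in I_1$. Then $1-\rho<ag$, so
$\E(\xi-1)^2\le3ag^2$. Since $e^w\le1+w+w^2$ for $w\le1$,
\[\E e^{-t(\xi-1)}\le1-tm+3\ell^6/s\le e^{-\ell/s}.\]
In this case $\P(D_k)\le e^{-\ell}$ for all $k\ge s$, and there is nothing more
to prove.

We may thus assume $tm\le\ell/(2u)$ for every $y\in I_1$. By \eqref{mgf2} and
Markov's inequality, for $s\le k<k'\le r$ and $y\in I_1$,
\[\P(Y_{k'}(y)-Y_k(y)>\delta_y)\le e^{-\ell+\ell/2+1}.\]
Suppose that none of these events occurs and that $D_k$ does. Then $B_k$ occurs,
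and the constraints on $I_1$ in the definition of $B_{k'}$ hold for all
$k'\in[k,r]$. Considering the first later time, if any, at which $R_{k'}$ fails,
we get
\begin{equation}\label{split}
\P\Big(\bigcup_{k=s}^rD_k\Big)\le\P(B_r)+\sum_{k=s}^{r-1}\P(B_k\setminus R_{k+1})+\eps.
\end{equation}

\medskip\noindent\emph{Step 2: the class $I_1$.} We show that
\begin{equation}\label{near}
\P(B_k)\le c\,\P(D_k)+\eps,\qquad s\le k\le r.
\end{equation}
Condition on $\Gamma_1,\ldots,\Gamma_k$. By Proposition \ref{P:loops},
$Y_k=\Sigma-b$, where $\Sigma$ has law $\CP(\lam)$ and
\[\lam=\sum_{i=1}^k\mu_{\Gamma_i},\qquad b=k-z-\sum_{i=1}^k1_{\Gamma_i}.\]
The variable $\beta_\Gamma(y)/g_y$ lies in $[0,1]$, and
\begin{equation}\label{beta}
\E\beta_\Gamma(y)=\E\xi(y)-\P(y\in\Gamma)\ge\rho_yg_y-\rho_y=a_yg_y.
\end{equation}
By Chernoff's bound, apart from an event of negligible probability,
$\sum_{i\le k}\beta_{\Gamma_i}(y)\ge sa_yg_y/2$ for all $y\in I_1$. When this
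holds, Proposition \ref{P:loops}(2) shows that $\sigma_y^2=\int v(y)^2d\lam$
satisfies
\[\sigma_y\ge\tfrac12g_y\sqrt{sa_y},\qquad
\int v(y)^i\,d\lam\le i!\,\sigma_y^2g_y^{i-2}.\]
In particular $g_y\le2\ell^{-7/2}\sigma_y$ and $\delta_y\le2\ell^{-2}\sigma_y$.
Apply Proposition \ref{P:shift} with $I=I_1$ and with $b$ replaced by $\infty$
on $I_4$. Averaging over the $\Gamma_i$,
\[\P(B_k)\le c\,\P(Y_k\le0\mbox{ off }I_4)+\eps.\]
With \eqref{four} this gives \eqref{near}.

\medskip\noindent\emph{Step 3: the classes $I_2$ and $I_3$.} We show that
\begin{equation}\label{exit}
\P(B_k\setminus R_{k+1})\le\frac cu\,\P(B_k)+\eps,\qquad s\le k<r.
\end{equation}
The probability that $B_k$ occurs and $Y_{k+1}(y)>0$ for some $y\in I_2$ is
bounded in this way by Proposition \ref{P:rare}. We use $\eta_i=\xi_i$, $j=k$,
$J=I_2$, and the vector $k-z$ as the threshold.

For $y\in I_3$ we have $f_y\le2\ell^7/s$, and so $g_y\le4/3$. By the equality in
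\eqref{beta} and Proposition \ref{P:loops}(2),
\[\P(y\in\Gamma)\ge\rho_yg_y-(g_y-1)\ge1-g_y/2\ge1/3.\]
Let $j=\lfloor s/6\rfloor$. Apart from an event of negligible probability, each
$y\in I_3$ lies in at least $j$ of the sets $\Gamma_1,\ldots,\Gamma_k$.
Condition on such sets. Then $\lam\ge j\mu_{I_3}$, so we can write
\[\Sigma=\eta_0+\eta_1+\cdots+\eta_j,\]
where the summands are independent and nonnegative and $\eta_1,\ldots,\eta_j$
have law $\CP(\mu_{I_3})$.

Every $\mu_\Gamma$ is dominated by $\mu$. Hence, on $I_3$, the vector
$\xi_{k+1}-1$ is stochastically dominated by a further independent vector
$\eta_{j+1}$ with law $\CP(\mu_{I_3})$. For $y\in I_3$,
\[\P(\eta_1(y)>0)=1-e^{-\log g_y}=f_y\le2\ell^7/s.\]
Condition on $\eta_0$ as well, and apply Proposition \ref{P:rare} with $J=I_3$
and threshold $b-\eta_0$. After averaging, the probability that $B_k$ occurs and
$Y_{k+1}(y)>0$ for some $y\in I_3$ is at most $c\ell^8s^{-1}\P(B_k)+\eps$. This
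proves \eqref{exit}.

The proposition follows from \eqref{split}, \eqref{near} and \eqref{exit}.
\end{proof}

\section{From windows to fixed times}\label{S:fixed}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\ell=\lceil K\log n\rceil$. Choose the absolute constant $K$ so large that,
for all $n\ge2$, $\ell$ is as large as was required above and the term $\eps$ in
Proposition \ref{P:window} is at most $1/n$. If $\ell^9>n$, then
$A_n\le n+1\le\ell^9$. So suppose $\ell^9\le n$.

Let $G^x_k$ be the event that $x$ is the first site to be visited $k+1$ times
and that this happens before $\zeta$. For each $k$,
\begin{equation}\label{one}
\sum_x\P(G^x_k)\le1.
\end{equation}
If $\sU_j=\{x\}$, then $x$ was the first site to be visited $N^x_j$ times. Since
$\zeta$ is independent of the chain and $\P(\zeta>n)\ge1/4$,
\begin{equation}\label{kill}
\E A_n\le4\sum_x\P\Big(\bigcup_{k=0}^nG^x_k\Big).
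\end{equation}

Let $s,u,r$ be as in Section \ref{S:window}. We claim that
\begin{equation}\label{claim}
\sum_x\P\Big(\bigcup_{k=s}^rG^x_k\Big)\le c.
\end{equation}
Let $\tau_x=\min\{j\ge0:X_j=x\}$. The quantities $q$ and $f_y$ now depend on
$x$. Note that $\sum_x\P(\tau_x<\zeta)\le\E\zeta=n$. The sites with $q^s<1/n$
therefore contribute at most 1 to \eqref{claim}.

For the other sites $q\ge q^u\ge e^{-\ell u/s}\ge1/2$. On $\{\tau_x<\zeta\}$,
let $z(y)$ be the number of visits to $y$ before $\tau_x$, and let $C_x$ be the
event that $\tau_x<\zeta$ and \eqref{head} fails. By the Markov property,
\[\P(z(y)>j,\ \tau_x<\zeta)=f_y^j\,\P(\tau_y<\tau_x<\zeta).\]
Consequently
\[\sum_x\P(C_x)\le2^{-\lfloor s/5\rfloor}\,\E\zeta^2\le c.\]

Condition on the path up to $\tau_x<\zeta$. The conditional probability of
$G^x_k$ is $q^k\P(D_k)$, with $D_k$ defined from the vector $z$. Decomposing
according to the first $k\ge s$ for which $G_k^x$ occurs, the conditional
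probability of $\bigcup_{k=s}^rG^x_k$ is at most
$q^s\P(\bigcup_{k=s}^rD_k)$. Also $q^s\le2q^k$ for $k\le r$. Applying
Proposition \ref{P:window} off $C_x$ and averaging,
\[\P\Big(\bigcup_{k=s}^rG^x_k\Big)\le c\,\P(G^x_r)+\frac cu\sum_{k=s}^{r-1}\P(G^x_k)
+\frac1n\P(\tau_x<\zeta)+\P(C_x).\]
Summing over $x$ and using \eqref{one} proves \eqref{claim}.

Let $s_0=\ell^9$ and $s_{i+1}=s_i+\lfloor s_i/\ell^8\rfloor$. Since
$s_{i+1}\ge(1+\frac12\ell^{-8})s_i$, at most $c\ell^8\log n$ of the $s_i$ are
less than or equal to $n$. Use \eqref{one} for each $k<\ell^9$ and \eqref{claim}
for each window $[s_i,s_{i+1}]$ with $s_i\le n$. By \eqref{kill},
\[\E A_n\le c\ell^9\le c(\log n)^9.\]

For the last assertion let $n_j=2^{2^j}$. By Markov's inequality and the
Borel-Cantelli lemma, $A_{n_j}\le j^2(\log n_j)^9$ for all large $j$, a.s. Since
$A_n$ is nondecreasing and $\log n_{j+1}=2\log n_j$, we get
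$A_n=O((\log n)^9(\log\log n)^2)$, a.s.
\end{proof}

\section{Random walks}\label{S:rw}

From now on the chain is not killed.

\begin{proof}[Proof of Theorem \ref{T:ties}]
Suppose first that the chain stays put with probability at least $\delta$ at
every site. At the first time that $x$ is a most visited site, the chain is at
$x$. With conditional probability at least $\delta$, $x$ is the unique most
visited site one step later. Thus $\delta\,\E\bar A_n\le\E A_{n+1}$.

In general, color the graph with $d+1$ colors so that neighbors receive
different colors. Let $C$ be a color class. The successive visits of $X$ to $C$
form a Markov chain, which we send to an added absorbing state if there are no
further visits. By hypothesis this chain stays put with probability at least
$\delta$. Any site of $C\cap\sU_j$ with $j\le n$ is a most visited site of this
chain at some time up to $n$. Apply the first paragraph and Theorem \ref{T:main}
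to each class, and add. The almost sure statement follows as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:escape}]
For every $k$, the walk almost surely crosses some edge back and forth $k$ times
in succession. So $N^*_n\to\infty$, and in the transient case this implies
$V_n\to\infty$.

Suppose the walk is recurrent. Consider the excursions from $x=o$, for which
\eqref{geom} still holds, and let $Z_k=\xi_1+\cdots+\xi_k$. Counting measure is
invariant, so $\E\xi(y)=1$ and $\rho_y=1/g_y$. Thus $\xi(y)$ has variance
$2g_y-2$ and $i$th moment at most $i!\,g_y^{i-1}$.

The number $g_y$ is $d$ times the effective resistance between $o$ and $y$; see
\cite[Chapter 2]{LP}. With $g_o=0$, it therefore changes by at most $d$ along an
edge. It is unbounded, since otherwise an excursion would visit infinitely many
sites with positive probability. The Green function $G$ of the walk killed at
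$o$ is symmetric and satisfies $G(y,y')\le g_{y'}$. Hence
\begin{equation}\label{gram}
\E\,\xi(y)\xi(y')\le G(y,y')+G(y',y)\le2\min(g_y,g_{y'}).
\end{equation}

Let $s$ be a large power of 2 and let $J=\lceil K\log\log s\rceil$, where $K$ is
an absolute constant to be chosen. For $1\le j\le J$ we can find $y_j$ such that
$\sigma_j^2=g_{y_j}$ lies between $4^{-j}s/\log s$ and twice this number. Define
\[W_j=\min_{s\le k\le2s}\frac{Z_k(y_j)-k}{\sigma_j\sqrt s},\qquad
\phi=\frac1J\sum_{j=1}^J\min\{1,(W_j-1)^+\}.\]
By the Berry-Esseen theorem, whose error here is at most
$c\sigma_j/\sqrt s$, we have $\P(Z_s(y_j)-s\ge4\sigma_j\sqrt s)\ge c$. By
Kolmogorov's inequality, with probability at least $1/2$ the process
$Z_k(y_j)-k$ stays within $2\sigma_j\sqrt s$ of its value at $s$ for
$s\le k\le2s$. These events are independent, so $\P(W_j\ge2)\ge c_0$ and
$\E\phi\ge c_0$.

Proposition \ref{P:tail} applies to $\phi$ with
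$H(v)=J^{-1}\sum_jv(y_j)/(\sigma_j\sqrt s)$. By \eqref{gram},
\[2s\,\E H(\xi)^2\le\frac c{J^2}\sum_{i,j}2^{-|i-j|}\le\frac cJ.\]
Therefore $\P(\phi=0)\le e^{-cJ}\le(\log s)^{-2}$ if $K$ is large enough. This is
summable over powers of 2. When $\phi>0$, some $W_j$ exceeds 1. So there is an
absolute constant $\gamma_1$ such that, a.s., for all large $s$,
\begin{equation}\label{high}
\max_yZ_k(y)\ge k+s(\log s)^{-\gamma_1},\qquad s\le k\le2s.
\end{equation}

Let $\gamma_2=2\gamma_1+2$, and let $R$ be the largest integer with
$R\log\#B(R)\le s(\log s)^{-\gamma_2}$. Let $\theta=\log\#B(R)+3\log s$. For
$y\in B(R)$ we have $g_y\theta\le dR\theta\le cd\,s(\log s)^{1-\gamma_2}$. By
\eqref{bern}, with probability at least $1-c/s^2$,
\begin{equation}\label{low}
Z_k(y)\le k+cd\,s(\log s)^{-\gamma_1-1/2},\qquad
y\in B(R)\setminus\{o\},\quad k\le2s+1.
\end{equation}
By the Borel-Cantelli lemma this too holds for all large $s$, a.s.

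If $N^o_n=k+1$, then $Z_k(y)\le N^y_n\le Z_{k+1}(y)$ for $y\ne o$. Choose $s$
with $s\le k\le2s$. For large $n$, \eqref{high} and \eqref{low} show that no
site of $B(R)$ is most visited. Hence
\[V_n\log\#B(V_n)>s(\log s)^{-\gamma_2}.\]
Since $N^o_n\to\infty$, the theorem follows with $\gamma=\gamma_2+1$.
\end{proof}

\end{document}
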